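\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref,geometry}

\newtheorem*{thm*}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Simple geodesics on punctured tori and the zeros of $\zeta(s)$]{On the error term for simple closed geodesics on punctured tori and the zeros of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McShane and Rivin proved that a hyperbolic once-punctured torus $X$ has $C_XL^2+O(L\log L)$ simple closed geodesics of length at most $L$. We determine the exact mean-square exponent of the error term for all $X$ outside a set of Hausdorff dimension at most one. It equals $\max\{\Theta,1-1/\omega(X)\}$, where $\Theta$ is the supremum of the real parts of the zeros of $\zeta(s)$ and $\omega(X)$ is a Diophantine exponent of the length norm. For almost every $X$ the exponent is $\Theta$. Hence the square-root bound, which McShane and Rivin conjectured for the modular torus, holds in mean square on almost every torus if and only if the Riemann hypothesis is true. Every exponent $\theta\in(\Theta,1]$ occurs, on a set of dimension $(4-3\theta)/(2-\theta)$. We also prove the pointwise bound $O(L^{1/(2-\Theta)+\eps})$ for almost every $X$, and an oscillation theorem for branches of the Markov tree.
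\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\subsection*{Context}
Let $\T$ be the Teichm\"uller space of complete hyperbolic structures of finite area on the once-punctured torus. It is a connected real-analytic surface. For $X\in\T$, let $N_X(L)$ be the number of unoriented simple closed geodesics of length at most $L$. These geodesics correspond to the pairs $\pm v$ of primitive vectors in $H_1(X,\Z)=\Z^2$. McShane and Rivin, \cite{MR1,MR2}, showed that their lengths are the values of a norm $\|\cdot\|_X$ on $\R^2$. If $2A_X$ is the area of its unit ball and $C_X:=A_X/\zeta(2)$, they deduced that
\begin{equation}\label{eq:MR}
E_X(L):=N_X(L)-C_XL^2=O(L\log L).
\end{equation}
On the modular torus this is the problem of counting Markov triples, studied by Zagier, \cite{Zag}. In that case McShane and Rivin conjectured the much stronger bound
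\begin{equation}\label{eq:conj}
E_X(L)=O(L^{1/2+\eps}).
\end{equation}
We refer to Risager, \cite{Ris}, for this conjecture and for recent progress on the error term, obtained from a finer study of the unit ball. The idea that a dense set of tori has an exceptionally large error also goes back to McShane and Rivin and is discussed in \cite{Ris}.

Mirzakhani, \cite{Mir}, found the main term for all hyperbolic surfaces of finite area, and Eskin, Mirzakhani and Mohammadi, \cite{EMM}, obtained a power saving on closed surfaces. The true size of the error has remained unknown. To our knowledge, no punctured torus was known to satisfy $E_X(L)=O(L^{1-\delta})$ for some $\delta>0$.

\subsection*{Results}
We measure the error by its mean-square exponent
$$
\theta(X):=\inf\Big\{\theta:\ \int_1^\infty E_X(L)^2\,L^{-2\theta-1}\,dL<\infty\Big\}.
$$
Thus \eqref{eq:MR} gives $\theta(X)\le1$, and \eqref{eq:conj} would give $\theta(X)\le 1/2$. Two quantities turn out to govern $\theta(X)$. The first is
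$$\Theta:=\sup\{\Re\rho:\ \zeta(\rho)=0\}\in[1/2,1].$$
The second, $\omega(X)\in[1,\infty]$, measures how well the one-sided tangents of the unit circle of $\|\cdot\|_X$ are approximated by rational directions. It is defined in \eqref{eq:omega}.

\begin{thm*}\leavevmode
\begin{enumerate}
\item For every $X\in\T$,
$$\theta(X)\le\max\Big\{\Theta,\ 1-\frac1{\omega(X)}\Big\}.$$
Equality holds for all $X$ outside a countable union $\mathcal Z$ of proper real-analytic subsets of $\T$, and also for all $X$ with $1-1/\omega(X)\ge\Theta$.
\item For almost every $X\in\T$ one has $\theta(X)=\Theta$, and
$$E_X(L)=O\big(L^{1/(2-\Theta)+\eps}\big),\qquad E_X(L)=\Omega_\pm\big(L^{\Re\rho}\big)$$
for every $\eps>0$ and every non-trivial zero $\rho$ of $\zeta(s)$.
\item If $\Theta<\theta\le1$, then $\{X\in\T:\theta(X)=\theta\}$ has Hausdorff dimension $(4-3\theta)/(2-\theta)$.
\end{enumerate}
\end{thm*}

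\begin{cor*}
The following are equivalent: the Riemann hypothesis; $\theta(X)=1/2$ for almost every $X$; $\theta(X)\le1/2$ on some subset of $\T$ of Hausdorff dimension greater than one.
\end{cor*}

The proofs are unconditional. If one inserts the bound $\Theta\le7/8$ of the recent preprint \cite{OAI}, then almost every torus has $\theta(X)\le 7/8$ and $E_X(L)=O(L^{8/9+\eps})$, and (3) applies to all $\theta\in(7/8,1]$.

We do not prove the pointwise conjecture \eqref{eq:conj}. Under the Riemann hypothesis we obtain it for almost every torus and all $L$ outside a set of finite logarithmic measure, whereas our pointwise exponent is $2/3$. Nor can we evaluate $\omega$ for the modular torus. What we can prove about Markov triples is collected in Sect.\ \ref{sect:markov}.

The argument runs as follows. Up to an error $e^{-cQ}$, the unit ball is a polygon with $O(Q^2)$ sides. This lets us expand $Z_X(s)=\frac12\sum_{v\ne0}\|v\|_X^{-s}$ into a rapidly convergent series of Barnes double zeta functions, which continues it to $\Re s>0$, analytically in $X$ (Prop.\ \ref{prop:Z}). The Mellin transform of $E_X$ is essentially $Z_X(s)/(s\zeta(s))$, so one has to show that $Z_X$ does not cancel the zeros of $\zeta$. We do this by pinching a geodesic: $Z_X(\rho)$ is then asymptotic to a non-zero multiple of $\zeta(\rho-1)$ (Prop.\ \ref{prop:nonzero}). The second lower bound comes from almost rational tangents, which force many lengths to cluster near an arithmetic progression (Prop.\ \ref{prop:cluster}). In Sect.\ \ref{sect:upper} we show that there is no third source of error, and in Sect.\ \ref{sect:metric} we determine the distribution of $\omega(X)$.

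The treatment of a single lattice triangle by Diophantine approximation and double zeta functions is due to Hardy and Littlewood, \cite{HL}. For primitive lattice points in smooth convex domains under the Riemann hypothesis, see Huxley and Nowak, \cite{HN}.

\section{The length norm and its tangents}
\subsection{Notation and standard facts}
We write $s=\sigma+it$, $|v|$ for the $\ell^1$-norm on $\R^2$, and $\langle y\rangle$ for the distance from $y$ to $\Z$. Linear forms on $\R^2$ are identified with vectors, and $h\wedge\lambda$ is the determinant of two of them. The letter $c$ denotes a positive constant which may change from line to line. Constants may depend on $\eps$ and on $X$. In the present section they are uniform for $X$ in a compact subset of $\T$. We usually drop the index $X$.

We have $\|v\|\asymp|v|$. For primitive $v$ put $\ell_v:=\|v\|$ and $x_v:=2\cosh(\ell_v/2)$. For every basis $(a,b)$ of $\Z^2$, the Fricke relations
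$$x_a^2+x_b^2+x_{a+b}^2=x_ax_bx_{a+b},\qquad x_{a+b}+x_{a-b}=x_ax_b$$
hold, and $(x_a,x_b,x_{a+b})$ identifies $\T$ with the set of positive solutions of the first equation. Consequently, the two numbers $\cosh(\ell_{a\pm b}/2)$ are, in some order,
\begin{equation}\label{eq:roots}
\cosh\tfrac{\ell_a}2\cosh\tfrac{\ell_b}2\pm\sqrt{S^2-1},\qquad S:=\sinh\tfrac{\ell_a}2\sinh\tfrac{\ell_b}2 .
\end{equation}
We also use the Fenchel--Nielsen coordinates $(\ell,\tau)\in(0,\infty)\times\R$ on $\T$, in which
\begin{equation}\label{eq:FN}
\ell_{e_1}=\ell,\qquad \cosh\tfrac12\ell_{ne_1+e_2}=\coth\tfrac\ell2\,\cosh\tfrac{n\ell+\tau}2\qquad(n\in\Z).
\end{equation}

\subsection{Farey pairs}
The \emph{Farey pairs} are the two initial pairs $(e_1,e_2)$ and $(e_2,-e_1)$ and all their descendants, where the children of $(a,b)$ are $(a,a+b)$ and $(a+b,b)$. Each is a basis of $\Z^2$. The \emph{cone} of $(a,b)$ is $\R_{\ge0}a+\R_{\ge0}b$, its \emph{height} is $|a|+|b|=|a+b|$, and its \emph{defect} is
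$$\delta(a,b):=\ell_a+\ell_b-\ell_{a+b}.$$
There are $O(n)$ pairs of height $n$. Every primitive vector in the cone of a pair is a member of that pair or of one of its descendants. For $Q\ge2$, let $\F_Q$ be the set of pairs of height $>Q$ whose parent has height $\le Q$. It has $O(Q^2)$ elements, their vectors satisfy $|a|,|b|\le Q$, and their cones tile the upper half-plane.

The exponential decay of the defect underlies \cite{Zag} and \cite{MR1}. We need it for complex parameters as well; compare Bowditch, \cite{Bow}.

\begin{lemma}\label{lem:defect}
For all Farey pairs of sufficiently large height, $\ell_{a+b}>\ell_{a-b}$. Moreover, every $X_0\in\T$ has a neighbourhood $\mathcal U$ in the complexification of $\T$, to which all $\ell_v$ extend holomorphically, such that on $\mathcal U$
$$|\ell_v-\ell_v(X_0)|\le\tfrac12\ell_v(X_0)\qquad\text{and}\qquad \delta(a,b)\ll e^{-c|a+b|}.$$
\end{lemma}

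\begin{proof}
Let $(a,b)$ have large height $n$, say with $|b|>|a|$. Its parent $(a,b-a)$ has height at least $n/2$, so $a$ and $b-a$ form an angle $O(1/n)$. Choose a linear form $\nu\le\|\cdot\|$ with $\nu(b-a)=\|b-a\|$. Then $\nu(a)=(1-O(1/n))\|a\|>0$, and so $\|a+b\|\ge\nu(b-a)+2\nu(a)>\|b-a\|$.

Thus $\ell_{a+b}$ belongs to the plus sign in \eqref{eq:roots}. In other words, $\delta(a,b)=\Phi(\ell_a,\ell_b)$, where $\Phi=\Phi(\alpha,\beta)$ solves
$$\cosh\tfrac{\alpha+\beta-\Phi}2=\cosh\tfrac{\alpha+\beta}2-S\big(1-\sqrt{1-S^{-2}}\big),\qquad S=\sinh\tfrac\alpha2\sinh\tfrac\beta2 .$$
Suppose that $\Re\alpha,\Re\beta\ge c$ and that $\Re(\alpha+\beta)$ is large. Then $|S|\asymp|\cosh\frac{\alpha+\beta}2|\asymp e^{\Re(\alpha+\beta)/2}$. Hence this equation has a unique small solution, which is holomorphic and satisfies $\Phi\ll e^{-\Re(\alpha+\beta)}$.

Fix a large $Q$, and choose $\mathcal U$ so small that the finitely many $\ell_v$ with $|v|\le Q$ extend to $\mathcal U$ with $|\ell_v/\ell_v(X_0)-1|\le1/4$. Extend the others by induction on $|v|$, using $\ell_{a+b}=\ell_a+\ell_b-\Phi(\ell_a,\ell_b)$. Let $r_n$ be the supremum of $|\ell_v/\ell_v(X_0)-1|$ over $\mathcal U$ and $|v|\le n$. If $n>Q$ and $r_{n-1}\le1/2$, the bound for $\Phi$ applies to the pairs of height $n$. It gives $\delta(a,b)\ll e^{-cn}$ and $r_n\le r_{n-1}+O(e^{-cn})$, with constants independent of $Q$. For $Q$ large enough, $r_n$ therefore never exceeds $1/2$.
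\end{proof}

\subsection{The exponent \texorpdfstring{$\omega(X)$}{omega(X)}}
For a Farey pair, let $\lambda_{a,b}$ be the linear form with $\lambda_{a,b}(a)=\ell_a$ and $\lambda_{a,b}(b)=\ell_b$.

\begin{lemma}\label{lem:flat}
Let $(a,b)$ have height $n$. Then $|\lambda_{a',b'}-\lambda_{a,b}|\ll e^{-cn}$ for each descendant $(a',b')$, and $\|v\|=\lambda_{a,b}(v)+O(e^{-cn}|v|)$ for all $v$ in the cone of $(a,b)$.
\end{lemma}

\begin{proof}
The form attached to a child of $(a,b)$ agrees with $\lambda_{a,b}$ on one of $a,b$ and differs from it by $\delta(a,b)$ on the other. The two forms are therefore at distance $\ll n\,\delta(a,b)\ll e^{-cn}$. Heights increase strictly from parent to child, so summation gives the first assertion. The second follows for primitive $v$, and then for all $v$ by homogeneity and continuity.
\end{proof}

Hence $\lambda_{a,b}$ converges along every infinite chain of successive children. Let $\Lambda_X$ be the set of these limits. Geometrically, the lines $\lambda=1$, $\lambda\in\Lambda_X$, are the one-sided tangents to the upper half of the unit circle. The set $\Lambda_X$ is compact and does not contain $0$. By Lem.\ \ref{lem:flat},
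\begin{equation}\label{eq:close}
\Lambda_X\ \text{ and }\ \{\lambda_{a,b}:(a,b)\in\F_Q\}\ \text{ are at Hausdorff distance }O(e^{-cQ}).
\end{equation}
We define
\begin{equation}\label{eq:omega}
\omega(X):=\sup\Big\{\omega:\ \min_{\lambda\in\Lambda_X}|h\wedge\lambda|\le|h|^{-\omega}\ \text{ for infinitely many }h\in\Z^2\Big\}.
\end{equation}
Dirichlet's theorem gives $\omega(X)\ge1$. If some $\lambda\in\Lambda_X$ has a rational direction, then $\omega(X)=\infty$. We note for later use that
\begin{equation}\label{eq:wedge}
|h\wedge\lambda_{a,b}|=|h(a)\ell_b-h(b)\ell_a|.
\end{equation}

\section{Lower bounds}
\subsection{The zeta function of the norm}
For $\sigma>2$ put
$$Z_X(s):=\frac12\sum_{v\in\Z^2\setminus\{0\}}\|v\|^{-s}=\zeta(s)\cdot s\int_0^\infty N_X(L)L^{-s-1}\,dL$$
and
$$B(s;\alpha,\beta):=\sideset{}{'}\sum_{\substack{m,n\ge0\\(m,n)\ne(0,0)}}(m\alpha+n\beta)^{-s}.$$
Here and below, a prime means that each vanishing summation index contributes a weight $1/2$.

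\begin{proposition}\label{prop:Z}
The function $Z_X(s)$ continues holomorphically to $\sigma>0$, $s\neq 2$. For each such $s$, it is a real-analytic function of $X\in\T$.
\end{proposition}

\begin{proof}
Let $\alpha,\beta$ lie in the region $|\arg z|\le\pi/4$, $|z|\ge c$. We have
$$\Gamma(s)B(s;\alpha,\beta)=\int_0^\infty k(y)y^{s-1}\,dy,\qquad k(y):=\tfrac14\big(\coth\tfrac{\alpha y}2\coth\tfrac{\beta y}2-1\big).$$
For $y\ge1$ one has $k(y)\ll e^{-cy}$. Since $\coth z=1/z+O(\min\{|z|,1\})$ for $|\arg z|\le\pi/4$, we also have $k(y)=1/(\alpha\beta y^2)+O(|\alpha|+|\beta|)$. So $B$ continues to $\sigma>0$, $s\ne2$, holomorphically in all three variables, and it is $O(|\alpha|+|\beta|)$ locally uniformly in $s$.

For a Farey pair set
$$R_{a,b}(s):=B(s;\ell_a,\ell_{a+b})+B(s;\ell_{a+b},\ell_b)-B(s;\ell_a,\ell_b).$$
Cutting the quadrant along its diagonal shows that this expression vanishes if $\ell_{a+b}$ is replaced by $\ell_a+\ell_b$. On the neighbourhood $\mathcal U$ of Lem.\ \ref{lem:defect} all $\ell_v$ satisfy $|\arg\ell_v|\le\pi/6$. Cauchy's estimate therefore gives
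\begin{equation}\label{eq:R}
R_{a,b}(s)\ll e^{-c|a+b|},
\end{equation}
uniformly on $\mathcal U$ and locally uniformly in $s$. Finally, for $\sigma>2$,
\begin{equation}\label{eq:Zseries}
Z_X(s)=2B(s;\ell_{e_1},\ell_{e_2})+\sum_{(a,b)}R_{a,b}(s).
\end{equation}
Indeed, if the sum is restricted to heights $\le Q$, the right hand side telescopes to $\sum_{\F_Q}B(s;\ell_a,\ell_b)$, and this tends to $Z_X(s)$ by Lem.\ \ref{lem:flat}. Both assertions now follow from \eqref{eq:R}.
\end{proof}

\subsection{Non-vanishing at the zeros of \texorpdfstring{$\zeta(s)$}{zeta(s)}}

\begin{proposition}\label{prop:nonzero}
If $\rho$ is a non-trivial zero of $\zeta(s)$, then $X\mapsto Z_X(\rho)$ does not vanish identically.
\end{proposition}

\begin{proof}
In \eqref{eq:FN} take $\tau=0$ and let $\ell\to0$. Then $W:=\ell_{e_2}\to\infty$. The function $\varphi(y):=\|ye_1+e_2\|$ is convex and $\ell$-Lipschitz. Hence \eqref{eq:FN} gives
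$$\varphi(y)=W+\ell|y|+O(1)\qquad(y\in\R),$$
with an absolute constant. Put $g:=\varphi^{-s}$ and $p(y):=\frac12\{y\}(1-\{y\})$. For $\sigma>2$, we sort the vectors by their second coordinate and apply the trapezoidal rule:
$$
Z_X(s)=\frac{\zeta(s)}{\ell^{s}}+\sum_{j\ge1}j^{-s}\sum_{m\in\Z}g(m/j)
=\frac{\zeta(s)}{\ell^{s}}+\zeta(s-1)\int_\R g(y)\,dy+\sum_{j\ge1}j^{-s-1}\int_\R p(jy)\,dg'(y).
$$
The measure $dg'=-s\varphi^{-s-1}d\varphi'+s(s+1)\varphi^{-s-2}\varphi'^2\,dy$ has total variation $O(\ell)$, locally uniformly in $\sigma>0$. So the last sum is holomorphic in $\sigma>0$ and is $O(\ell)$. Moreover,
$$\int_\R g(y)\,dy=\frac{2W^{1-s}}{\ell(s-1)}+\int_\R\big(\varphi(y)^{-s}-(W+\ell|y|)^{-s}\big)\,dy,$$
where the second integral is holomorphic in $\sigma>0$ and is $O(W^{-\sigma}/\ell)$. These constants are independent of $\ell$. By analytic continuation we may put $s=\rho$, and we obtain
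$$Z_X(\rho)=\frac{2W^{1-\rho}}{\ell(\rho-1)}\big(\zeta(\rho-1)+o(1)\big)\qquad(\ell\to0).$$
As $-1<\Re(\rho-1)<0$, we have $\zeta(\rho-1)\ne0$.
\end{proof}

Let $\mathcal Z$ be the set of all $X$ for which $Z_X$ vanishes at some non-trivial zero of $\zeta(s)$. By the last two propositions, $\mathcal Z$ is a countable union of proper real-analytic subsets of $\T$. In particular, its Hausdorff dimension is at most one.

\begin{proposition}\label{prop:Omega}
If $X\notin\mathcal Z$, then $\theta(X)\ge\Theta$, and $E_X(L)=\Omega_\pm(L^{\beta})$ for every non-trivial zero $\rho=\beta+i\gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:MR}, the function $G(s):=\int_1^\infty E_X(L)L^{-s-1}dL$ is holomorphic for $\sigma>1$. It equals
$$\frac{Z_X(s)}{s\zeta(s)}-\frac{C_X}{s-2}-\int_0^1N_X(L)L^{-s-1}\,dL,$$
and the last integral is entire. Thus $G$ continues meromorphically to $\sigma>0$, has no real pole there, and has a pole at every $\rho$. By the Cauchy--Schwarz inequality, the integral defining $G$ is holomorphic for $\sigma>\theta(X)$. Hence $\theta(X)\ge\Theta$.

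The second assertion follows by Landau's classical argument. Suppose that $\pm E_X(L)\le rL^\beta$ for all large $L$, with a fixed sign and some $r>0$. The Mellin transform of $rL^\beta\mp E_X(L)$ on $[1,\infty)$ is $G_1(s):=r/(s-\beta)\mp G(s)$. The Mellin transform of an eventually non-negative function is singular at its abscissa of convergence, \cite[Lem.\ 15.1]{MV}. So the integral converges for $\sigma>\beta$, and $|G_1(\sigma+i\gamma)|\le G_1(\sigma)+O(1)$. Letting $\sigma\to\beta^+$, we find that the pole at $\rho$ is simple and that $r\ge|\operatorname{Res}_\rho G|$. Hence $r$ cannot be arbitrarily small.
\end{proof}

\subsection{Almost rational tangents}

\begin{proposition}\label{prop:cluster}
If $\omega(X)>1$, then $\theta(X)\ge1-1/\omega(X)$.
\end{proposition}

\begin{proof}
Fix $\omega>1$ and $\eps>0$ with $\omega+\eps<\omega(X)$. There are $h\in\Z^2$, with $H:=|h|$ arbitrarily large, and $\lambda\in\Lambda_X$ such that $|h\wedge\lambda|\le H^{-\omega-\eps}$. After changing the sign of $h$ if necessary,
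$$\lambda=\kappa h+O(H^{-1-\omega-\eps}),\qquad \kappa\asymp 1/H.$$
Put $T:=H^\omega$ and $Q:=C\log T$, with a large constant $C$. Let $(a,b)$ be the member of $\F_Q$ on a chain defining $\lambda$. By Lem.\ \ref{lem:flat}, every $v\in\Z^2$ in its cone with $\|v\|\le2T$ satisfies
$$\big|\|v\|-\kappa h(v)\big|\le w,\qquad\text{where } w\ll H^{-1-\eps}.$$
This cone contains $\gg T^2/Q^2$ primitive vectors with $T\le\|v\|\le2T$. Indeed, take $v=ma+nb$ with $m,n$ coprime and $m\ell_a,n\ell_b\in[0.6\,T,0.9\,T]$, and recall that $1\ll\ell_a,\ell_b\ll Q$.

Consider the $O(TH)$ windows $[k\kappa-w,k\kappa+w]$, $k\in\Z$, which meet $[T,2T]$. Let $J_k$ be the number of simple closed geodesics with length in the $k$-th window. We have shown that $\sum_kJ_k\gg T^2/Q^2$. Call $k$ \emph{heavy} if $J_k\ge J:=c_1T/(HQ^2)$. For a small enough constant $c_1$, the heavy $k$ still contribute $\gg T^2/Q^2$ to this sum.

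Put $r:=c_2J/T$, with a small constant $c_2$. For large $H$ we have $4w<r<\kappa$. If $(L,L+r]$ contains the window of a heavy $k$, then
$$E_X(L+r)-E_X(L)\ge J_k-O(Tr)\ge J_k/2.$$
These $L$ form an interval of length at least $r/2$, and the intervals belonging to different $k$ are disjoint. Therefore
$$\int_{T/2}^{3T}E_X(L)^2\,dL\gg r\sum_{k\text{ heavy}}J_k^2\gg\frac{rJT^2}{Q^2}\gg\frac{T^{3-2/\omega}}{(\log T)^6}.$$
As $T$ is arbitrarily large, $\theta(X)\ge1-1/\omega$. Now let $\omega\to\omega(X)$.
\end{proof}

\section{Upper bounds}\label{sect:upper}
In this section $X$ is fixed and $\eta:=1-1/\omega(X)\in[0,1]$.

\subsection{All lattice points}
For $L>0$ put $\Delta(L):=\frac12\#\{v\in\Z^2:0<\|v\|\le L\}-A_XL^2$. M\"obius inversion gives
\begin{equation}\label{eq:mobius}
E_X(L)=\sum_{d\ge1}\mu(d)\Delta(L/d).
\end{equation}
The series converges absolutely, because $\Delta(u)=-A_Xu^2$ for small $u$.

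\begin{proposition}\label{prop:Delta}
For every $\eps>0$ one has $\Delta(L)\ll L^{\eta+\eps}$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Convexity gives $\Delta(L)\ll L$, so we may assume that $\omega(X)<\omega<\infty$. Then $|h\wedge\lambda|\gg|h|^{-\omega}$ for all $h\in\Z^2\setminus\{0\}$ and $\lambda\in\Lambda_X$.

Let $Q:=C\log L$, with $C$ large in terms of $X$ and $\omega$. Replace the norm by $\lambda_{a,b}$ on the cone of each $(a,b)\in\F_Q$. By Lem.\ \ref{lem:flat}, this changes the norm, and hence also $A_X$, by a factor $1+O(L^{-3})$. By monotonicity, it therefore suffices to show that
\begin{equation}\label{eq:triangle}
\sideset{}{'}\sum_{\substack{m,n\ge0\\ m\ell_a+n\ell_b\le y}}1=\frac{y^2}{2\ell_a\ell_b}+O(L^{1-1/\omega+\eps})
\end{equation}
uniformly for $y\asymp L$ and for the $O(Q^2)$ pairs $(a,b)\in\F_Q$.

Put $\xi:=\ell_a/\ell_b$ and $\psi(u):=\{u\}-\frac12$. The left hand side of \eqref{eq:triangle} equals
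$$\sideset{}{'}\sum_{0\le m\le y/\ell_a}\Big(\frac y{\ell_b}-m\xi-\psi\Big(\frac y{\ell_b}-m\xi\Big)\Big).$$
The linear terms sum to $y^2/(2\ell_a\ell_b)+O(Q)$. By the inequalities of Koksma and Erd\H os--Tur\'an, \cite[Ch.\ 2]{KN}, the remaining sum is
\begin{equation}\label{eq:ET}
\ll\frac LH+\sum_{1\le k\le H}\frac1{k\langle k\xi\rangle}\qquad(1\le H\le L).
\end{equation}
Let $j$ be the integer nearest to $k\xi$, and define $h\in\Z^2$ by $h(a)=j$, $h(b)=k$. Then $0<|h|\ll kQ^2$. By \eqref{eq:wedge}, \eqref{eq:close} and the choice of $C$,
$$\ell_b\langle k\xi\rangle=|h\wedge\lambda_{a,b}|\ge c|h|^{-\omega}-O(|h|e^{-cQ})\gg(kQ^2)^{-\omega}\qquad(1\le k\le 2L).$$
So, for $1\le K\le H$, the points $k\xi$ with $0\le k<2K$ are $\gg K^{-\omega}Q^{-2\omega-1}$ apart modulo $1$. The range $K\le k<2K$ thus contributes $\ll K^{\omega-1}L^\eps$ to \eqref{eq:ET}. The choice $H=L^{1/\omega}$ proves \eqref{eq:triangle}.
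\end{proof}

\subsection{Primitive lattice points}
We use the standard bounds
\begin{equation}\label{eq:little}
\frac1{\zeta(s)}\ll(1+|t|)^\eps\quad(\sigma\ge\sigma_0>\Theta),\qquad \sum_{d\le D}\mu(d)d^{-it}\ll D^{\Theta+\eps}(1+|t|)^\eps .
\end{equation}
They are trivial if $\Theta=1$. Otherwise the first follows by Littlewood's argument, cf.\ \cite[\S14.2]{Tit}, and the second follows from it by Perron's formula.

Write $\Delta=\Delta_0+\sum_U\Delta_U$, where $U$ runs over $1,2,4,\dots$, and where $\Delta_0$ and $\Delta_U$ are the restrictions of $\Delta$ to $(0,1)$ and $[U,2U)$. Let $\widehat F(s):=\int_0^\infty F(u)u^{-s-1}du$.

\begin{lemma}\label{lem:blocks}
Uniformly for $0\le\sigma\le7/4$ and $T\ge1$, we have $\widehat{\Delta_0}(s)\ll(1+|t|)^{-1}$ and
$$\int_\R|\widehat{\Delta_U}(s)|^2dt\ll U^{2\eta-2\sigma+\eps},\qquad \int_{|t|>T}|\widehat{\Delta_U}(s)|^2dt\ll\frac{U^{2+\eta-2\sigma+\eps}}T.$$
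\end{lemma}

\begin{proof}
The function $\Delta_0(e^y)e^{-\sigma y}$ is integrable and of bounded variation, which gives the first bound. The function $F(y):=\Delta_U(e^y)e^{-\sigma y}$ is supported on an interval of length $\log 2$ and has total variation $O(U^{2-\sigma})$. It is $O(U^{\eta-\sigma+\eps})$ by Prop.\ \ref{prop:Delta}. Plancherel's theorem gives the second bound. For the third, note that $\int|F(y+r)-F(y)|^2dy\ll rU^{2+\eta-2\sigma+\eps}$. Now apply Plancherel's theorem again and average over $0<r<2/T$.
\end{proof}

\begin{proposition}\label{prop:L2}
One has $\theta(X)\le\max\{\Theta,\eta\}$.
\end{proposition}

\begin{proof}
The function $\widehat\Delta$ is holomorphic for $\eta<\sigma<2$, and \eqref{eq:mobius} gives $\widehat{E_X}=\widehat\Delta/\zeta$ for $1<\sigma<2$. Let $\max\{\Theta,\eta\}<\sigma_0<3/2$. We split the integral at $|t|=U^2$ and use Lem.\ \ref{lem:blocks} and \eqref{eq:little}. This gives
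$$\int_\R|\widehat{\Delta_U}(s)/\zeta(s)|^2dt\ll U^{2\eta-2\sigma_0+O(\eps)}\qquad(\sigma_0\le\sigma\le7/4).$$
The corresponding integral for $\Delta_0$ is $O(1)$. Summing the $L^2$-norms over $U$, we see that the holomorphic function $\widehat\Delta/\zeta$ has bounded $L^2$-norms on the vertical lines of this strip. By the Paley--Wiener theorem for strips, it is the Mellin transform of a function in $L^2(L^{-2\sigma_0-1}dL)$. Comparison on the line $\sigma=3/2$ shows that this function is $E_X$.
\end{proof}

\begin{proposition}\label{prop:pointwise}
One has $E_X(L)\ll L^{\vartheta+\eps}$, where
$$\vartheta:=1-\frac{(1-\eta)(1-\Theta)}{2-\Theta-\eta/2}.$$
\end{proposition}

\begin{proof}
As $N_X$ is non-decreasing, $E_X(L)$ lies, up to $O(1)$, between the averages of $E_X(Le^y)$ over $-L^{-2}<y<0$ and over $0<y<L^{-2}$. We insert \eqref{eq:mobius} into either average. By partial summation and \eqref{eq:little}, $\Delta_0$ contributes $O(L^{\Theta+\eps})$.

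The contribution of $\Delta_U$ involves only $L/(4U)<d\le2L/U$. By Prop.\ \ref{prop:Delta} it is $O(L^{1+\eps}U^{\eta-1})$. By Mellin inversion it also equals
$$\frac1{2\pi}\int_\R\widehat{\Delta_U}(it)\,m(t)\,L^{it}\sum_{L/(4U)<d\le2L/U}\mu(d)d^{-it}\,dt,$$
where $m(t)\ll\min\{1,L^2/|t|\}$ is the average of $e^{ity}$. By Lem.\ \ref{lem:blocks} and the Cauchy--Schwarz inequality, the integral of $|\widehat{\Delta_U}(it)|$ over $|t|\le1$, or over any range $T<|t|\le2T$, is $O(U^{1+\eta/2+\eps})$. Together with \eqref{eq:little}, this gives the second bound $O(L^{\Theta+\eps}U^{1-\Theta+\eta/2})$.

The first bound is non-increasing in $U$ and the second is non-decreasing. They agree, with the value $L^{\vartheta+\eps}$, when $U^{2-\Theta-\eta/2}=L^{1-\Theta}$. It remains to sum over the $O(\log L)$ values $U\le2L$.
\end{proof}

\section{The distribution of \texorpdfstring{$\omega(X)$}{omega(X)}}\label{sect:metric}
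\subsection{Farey pairs as coordinates}
Fix a Riemannian metric on $\T$, and write $\Psi_{a,b}:=(\ell_a,\ell_b):\T\to\R^2$.

\begin{lemma}\label{lem:coord}
Let $K\subset\T$ be compact, and let $(a,b)$ be a Farey pair of sufficiently large height $n$. If $X,X'\in K$ and $|\Psi_{a,b}(X)-\Psi_{a,b}(X')|\le r\le c/n$, then $X$ and $X'$ are at distance $O(nr)$. The constants depend only on $K$.
\end{lemma}

\begin{proof}
We work on a compact neighbourhood $K'$ of $K$. There $\Psi_{a,b}$ is injective, because it determines $\ell_{a+b}$ by \eqref{eq:roots} and Lem.\ \ref{lem:defect}. On the smooth surface $x^2+y^2+z^2=xyz$, $x,y,z>0$, the form
$$\varpi:=\frac{dx\wedge dy}{2z-xy}=\frac{dy\wedge dz}{2x-yz}=\frac{dz\wedge dx}{2y-zx}$$
is regular and vanishes nowhere. (It is a multiple of the Weil--Petersson form.) Taking $(x,y,z)=(x_a,x_b,x_{a+b})$, these identities show that $dx_a\wedge dx_b/(x_{a+b}-x_{a-b})$ is, up to sign, the same form $\varpi$ for all Farey pairs. By \eqref{eq:roots},
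$$d\ell_a\wedge d\ell_b=\pm4\sqrt{1-S^{-2}}\;\varpi .$$
So the Jacobian of $\Psi_{a,b}$ has absolute value $\asymp1$ on $K'$. Lem.\ \ref{lem:defect} and Cauchy's estimate give $d\Psi_{a,b}\ll n$, and hence also $(d\Psi_{a,b})^{-1}\ll n$. Therefore the segment from $\Psi_{a,b}(X)$ to $\Psi_{a,b}(X')$ lifts to a path in $K'$ which starts at $X$ and has length $O(nr)$. By injectivity, it ends at $X'$.
\end{proof}

\subsection{Hausdorff dimension}

\begin{proposition}\label{prop:dim}
For almost every $X$ one has $\omega(X)=1$. For $1<\omega\le\infty$, the set $\{X:\omega(X)=\omega\}$ has Hausdorff dimension $1+2/(1+\omega)$.
\end{proposition}

\begin{proof}
Let $1<\omega<\infty$, let $K$ be compact, and let $X\in K$ satisfy $\omega(X)>\omega$. For $H$ a power of $2$, put $Q:=C\log H$, with $C$ large in terms of $K$ and $\omega$. By \eqref{eq:close} and \eqref{eq:wedge}, for infinitely many $H$ there are $h\in\Z^2$ and $(a,b)\in\F_Q$ with
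$$H\le|h|<2H,\qquad |h(a)\ell_b-h(b)\ell_a|\le2H^{-\omega}.$$
Since $|h(a)|+|h(b)|\gg H/Q$, the point $\Psi_{a,b}(X)$ lies within $O(QH^{-1-\omega})$ of a segment of length $O(Q)$ which depends only on $h,a,b$. By Lem.\ \ref{lem:coord}, the points of $K$ with this property are covered by $O(H^{1+\omega})$ sets of diameter $O(Q^2H^{-1-\omega})$. There are $O(H^2Q^2)$ choices of $h,a,b$. Summing over $H$, we conclude that
\begin{equation}\label{eq:dimupper}
\dim_H\{X:\omega(X)>\omega\}\le\frac{3+\omega}{1+\omega}=1+\frac2{1+\omega}.
\end{equation}
This proves the first assertion and all the upper bounds.

For the lower bounds, let $\lambda\in\Lambda_X$ be the limit along the chain $(e_1,ne_1+e_2)$. By \eqref{eq:FN},
$$\lambda(e_1)=\ell,\qquad\lambda(e_2)=\tau+2\log\coth\tfrac\ell2 .$$
So $\ell$ and $\xi:=\lambda(e_2)/\lambda(e_1)$ are global analytic coordinates on $\T$. If $\xi$ is rational, then $\omega(X)=\infty$, which settles the case $\omega=\infty$.

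Let $\omega<\infty$ and $\alpha:=2/(1+\omega)$. If $\langle q\xi\rangle<q^{-\omega}$ for infinitely many integers $q\ge1$, then $\omega(X)\ge\omega$. By Jarn\'ik's theorem, \cite{Jar}, the set of these $\xi$ has infinite $\alpha$-dimensional Hausdorff measure. Its product with an interval therefore has positive $(1+\alpha)$-dimensional measure, \cite[Ch.\ 7]{Fal}, and so has $\{X:\omega(X)\ge\omega\}$. On the other hand, \eqref{eq:dimupper} shows that $\{X:\omega(X)>\omega\}$ is a countable union of sets of dimension less than $1+\alpha$. Hence $\{X:\omega(X)=\omega\}$ has positive $(1+\alpha)$-dimensional measure.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of the Main Theorem]
The inequality in (1) is Prop.\ \ref{prop:L2}. If $1-1/\omega(X)\ge\Theta$, then equality holds by Prop.\ \ref{prop:cluster}. If $1-1/\omega(X)<\Theta$ and $X\notin\mathcal Z$, it holds by Prop.\ \ref{prop:Omega}.

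By Prop.\ \ref{prop:dim}, almost every $X$ lies outside $\mathcal Z$ and has $\omega(X)=1$. For such $X$, assertion (2) follows from (1), from Prop.\ \ref{prop:pointwise} with $\eta=0$, and from Prop.\ \ref{prop:Omega}.

Finally, let $\Theta<\theta\le1$. By (1), we have $\theta(X)=\theta$ if and only if $\omega(X)=1/(1-\theta)$. By Prop.\ \ref{prop:dim}, this set has dimension
$$1+\frac{2(1-\theta)}{2-\theta}=\frac{4-3\theta}{2-\theta},$$
which is (3).
\end{proof}

\begin{proof}[Proof of the Corollary]
The first statement implies the second by part (2) of the Main Theorem, and the second implies the third. A set of dimension greater than one contains some $X\notin\mathcal Z$. So the third statement gives $\Theta\le\theta(X)\le1/2$, by Prop.\ \ref{prop:Omega}.
\end{proof}

\begin{remark}\label{rem:saving}
Suppose that $\Theta<1$, as asserted in \cite{OAI}. Then Prop.\ \ref{prop:cluster} and Prop.\ \ref{prop:pointwise} show, for every $X$, that $E_X(L)=O(L^{1-\delta})$ for some $\delta>0$ if and only if $\omega(X)<\infty$. This condition fails whenever the coordinate $\xi$ in the proof of Prop.\ \ref{prop:dim} is a Liouville number. So it holds outside a set of dimension one, but fails on a residual set.
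\end{remark}

\section{Complements on Markov triples}\label{sect:markov}
\subsection{The whole tree}
Let $X_0$ be the modular torus, marked so that $(x_{e_1},x_{e_2},x_{e_1+e_2})=(3,3,6)$. The numbers $x_v/3$ are the Markov numbers. For $y\ge2$, the number of unordered Markov triples with largest entry at most $y$ is $1+\frac16N_{X_0}(L)$, where $2\cosh(L/2)=3y$. By Prop.\ \ref{prop:cluster}, conjecture \eqref{eq:conj} implies the Diophantine statement $\omega(X_0)\le2$. In particular, it implies that no element of $\Lambda_{X_0}$ has a rational direction. Conversely, $\omega(X_0)\le2$ and the Riemann hypothesis together imply \eqref{eq:conj} in mean square, by Prop.\ \ref{prop:L2}.

\subsection{Branches of the tree}
We do not know whether $X_0\in\mathcal Z$. However, the exceptional set disappears if one counts in thin cones. For $X\in\T$ and $n\ge1$, let $E_{X,n}(L)$ be the number of primitive $v$ with $\|v\|\le L$ in the cone of $(e_1,ne_1+e_2)$, minus $\zeta(2)^{-1}$ times the area of this region. The two boundary vectors are counted with weight $1/2$. On $X_0$, the primitive vectors inside these cones parametrize the branches of the Markov tree which descend from $(1,2,5)$, $(1,5,13)$, $(1,13,34)$, and so on.

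\begin{proposition}
Let $X\in\T$ be arbitrary, and let $\rho$ be a non-trivial zero of $\zeta(s)$. Then $E_{X,n}(L)=\Omega_\pm(L^{\Re\rho})$ for all sufficiently large $n$. In particular, if the bound \eqref{eq:conj} holds for infinitely many of the above branches of the Markov tree, then the Riemann hypothesis is true.
\end{proposition}

\begin{proof}
Put $\alpha:=\ell_{e_1}$ and $\beta:=\ell_{ne_1+e_2}\asymp n$. Let $Z_n(s)$ be the sum of $\|v\|^{-s}$ over the non-zero lattice points of the cone, with weight $1/2$ on the boundary. As in \eqref{eq:Zseries}, $Z_n(s)$ is the sum of $B(s;\alpha,\beta)$ and of the terms $R_{a,b}(s)$ attached to $(e_1,ne_1+e_2)$ and its descendants. So $Z_n$ continues to $\sigma>0$, $s\ne2$, and $Z_n(\rho)=B(\rho;\alpha,\beta)+O(e^{-cn})$ by \eqref{eq:R}. The trapezoidal rule gives, for $\sigma>0$,
$$B(s;\alpha,\beta)=\frac{\zeta(s)}{2\alpha^{s}}+\frac{\zeta(s-1)\beta^{1-s}}{\alpha(s-1)}+s(s+1)\alpha^2\sum_{j\ge1}\int_0^\infty \frac{p(y)\,dy}{(y\alpha+j\beta)^{s+2}},$$
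with $p$ as in the proof of Prop.\ \ref{prop:nonzero}. At $s=\rho$ the first term vanishes. As $n\to\infty$, the second term tends to infinity in absolute value and the third tends to zero. Hence $Z_n(\rho)\ne0$ for large $n$. Convexity and M\"obius inversion give $E_{X,n}(L)\ll L\log L$, so the proof of Prop.\ \ref{prop:Omega} applies with $Z_n$ in place of $Z_X$.
\end{proof}

\end{document}
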